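\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Co}{\mathbf C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\title{Eternal and ancient mean curvature flows asymptotic to a minimizing quadratic cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}{\small
{\bfseries Abstract.}
We classify the ancient mean curvature flows whose tangent flow at $-\infty$ is the Simons cone, or any other area-minimizing quadratic cone, with multiplicity one. No symmetry, convexity or one-sidedness is assumed. Up to translations and scaling, such a flow is the cone, one of the two Hardt--Simon minimal hypersurfaces, or, until its first singular time, one of two new mean convex flows which cross the cone and pinch off. We also prove a Liouville theorem: the flow is static if it is smooth and eternal, or if it lies on one side of the cone. As an application, we show that at a singularity modelled on such a cone, every blowup at points of maximal curvature is a Hardt--Simon hypersurface.}
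\end{quote}

\tableofcontents

\section{Introduction}

Blowup limits of mean curvature flow are ancient solutions, defined on a time interval $(-\infty,T)$. At type~II singularities one also obtains eternal solutions, for which $T=\infty$. By Huisken's monotonicity formula, an ancient flow with bounded area ratios looks self-similar at large scales, and one would like to know all flows with a given self-similar model. For shrinking cylinders this has been achieved; see \cite{ADS,CHH,BL} and the references there. Much less is known when the model is singular.

We study this problem for the quadratic cones
\[
\Co=\{z=(x,y)\in\R^{p+1}\times\R^{q+1}:|y|=\kappa|x|\},\qquad \kappa=\sqrt{q/p},
\]
where $p,q\ge1$. They are minimal hypersurfaces of dimension $n=p+q+1$. We always assume that $\Co$ is area-minimizing, that is,
\begin{equation}\label{range}
p+q\ge7,\qquad\text{or}\qquad p+q=6\ \text{ and }\ p,q\ge2.
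\end{equation}
The case $p=q=3$ is the Simons cone. By a \emph{flow} we mean a unit-regular integral Brakke flow of hypersurfaces. This class contains the smooth properly embedded flows and their weak limits. An ancient flow $M=(M_t)$ in $\R^{n+1}$ is \emph{asymptotic to $\Co$} if, for some sequence $R_i\to\infty$, the flows $R_i^{-1}M_{R_i^2t}$ converge for $t<0$ to $\Co$ with multiplicity one.

The obvious examples are static. By \cite{BDG,HS}, the two sides $\{\pm(|y|-\kappa|x|)>0\}$ of $\Co$ are foliated by the dilations of smooth minimal hypersurfaces $S^\pm$. We call these dilations \emph{leaves}. They approach $\Co$ at the rate $|z|^\gamma$, where
\[
\gamma:=\tfrac12\Bigl(2-n+\sqrt{(n-2)^2-4(n-1)}\Bigr)\in[-2,-1).
\]
Two related numbers will appear often:
\[
m:=1-\gamma\in(2,3],\qquad D:=n+2\gamma\ge3.
\]
Simon and Solomon \cite{SS} showed that there are no other static examples (see also \cite{ES}).

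\begin{theorem}\label{thm-SS}
A minimal hypersurface asymptotic to $\Co$ is a translate of $\Co$ or of a leaf.
\end{theorem}

For time-dependent flows, the strongest result we know of is due to Park \cite{Pa}.

\begin{theorem}\label{thm-Park}
Let $n\ge9$, and let $M$ be a smooth, properly embedded ancient flow whose only tangent flow at $-\infty$ is $\Co$. If $M$ lies on one side of $\Co$ and is mean convex, then it is a static leaf.
\end{theorem}

Without mean convexity, Park determines the leading asymptotics of one-sided flows. He poses the problem of finding all ancient flows asymptotic to $\Co$, and he predicts both that mean convexity can be dropped from Theorem~\ref{thm-Park} and that a nonstatic flow exists. We solve this problem in the whole range \eqref{range} and confirm both predictions. Our first result is a Liouville theorem.

\begin{theorem}\label{thm-L}
Let $M$ be an ancient flow asymptotic to $\Co$.
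\begin{itemize}
\item[(i)] If $M$ is smooth, properly embedded and eternal, then it is a translate of a static leaf.
\item[(ii)] If $M$ lies in the closure of one side of $\Co$, then it is the static cone or a static leaf.
\end{itemize}
\end{theorem}

In (i), ``eternal'' cannot be replaced by ``ancient'', even for symmetric mean convex flows.

\begin{theorem}\label{thm-E}
There is a smooth ancient flow
\[
\cA^+_t=\{|y|=w(|x|,t)\},\qquad t<0,
\]
asymptotic to $\Co$, such that $w>0$, $w_t<0$, and $w(0,t)\to0$ as $t\to0$. As $t\to-\infty$, the hypersurfaces $|t|^{-1/m}\cA^+_t$ converge locally smoothly to $S^+$, and $\cA^+_t$ crosses $\Co$ where $|z|^2=(2D+o(1))|t|$.
\end{theorem}

Exchanging the roles of $x$ and $y$ gives a second flow $\cA^-$, associated with $S^-$. These two flows complete the list.

\begin{theorem}\label{thm-C}
Let $M$ be an ancient flow asymptotic to $\Co$. After a translation in space and time and a parabolic dilation, either $M$ is one of the static flows $\Co$, $S^+$, $S^-$, or $M$ coincides with one of $\cA^+$, $\cA^-$ at all negative times at which it is defined.
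\end{theorem}

In Section~\ref{sec-appl} we apply our results to singularities of smooth flows with tangent flow $\Co$, such as those of Vel\'azquez \cite{Ve}. We show that their blowup profile is always a leaf.

The strategy comes from the work of Pol\'a\v cik and Quittner \cite{PQ} on radial solutions of $u_t=\Delta u+u^p$ above the Lepin exponent. They regard an entire solution, in similarity variables, as an orbit leaving the singular steady state. That state has just two unstable modes. The first is accounted for by the regular steady states, and the second changes sign and is excluded by counting intersections. The cone $\Co$ has the same structure: apart from translations, it has exactly two unstable modes. The first gives the leaves and the second gives $\cA^\pm$. The possibility of transferring Liouville theorems from that equation to mean curvature flow was raised by Sourdis \cite{So}, and the spectrum of $\Co$ is also the basis of \cite{Pa}.

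Without symmetry, intersection numbers are not available. We replace them by a maximum principle whose barriers can pass through the vertex of the cone (Lemma~\ref{le-max}) and by a linking argument (Lemma~\ref{le-link}). Several other devices are borrowed. Trapping a hypersurface between leaves in order to control it near the vertex is done in \cite{ES,ESz}. Three-scale inequalities go back to \cite{Si}. Removing unstable modes from the difference of two solutions by symmetries is familiar from \cite{ADS}.

\begin{remark}
We make no claim about the uniqueness of weak continuations of $\cA^\pm$ past their singular time. We also do not treat the quadratic cones outside the range \eqref{range}, since we use the foliations on both sides of the cone.
\end{remark}

Section~\ref{sec-pre} collects facts about flows and leaves, the maximum principle, and the linear theory. Theorem~\ref{thm-L} is proved in Section~\ref{sec-L}, and Theorems~\ref{thm-E} and~\ref{thm-C} in Section~\ref{sec-C}. Section~\ref{sec-appl} contains the application to singularities.

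\section{Preliminaries}\label{sec-pre}

After a shift in time, the interval of definition of an ancient flow is $I=(-\infty,0)$ or $I=\R$. We treat both cases together and write
\[
Q_R:=B_R\times\bigl((-R^2,R^2)\cap I\bigr),\qquad \vr:=(|z|^4+t^2)^{1/4}.
\]
The letters $c,C$ denote positive constants, and $a\asymp b$ means $ca\le b\le Ca$. A smooth flow or a cone, regarded as a Brakke flow, has multiplicity one.

\subsection{Brakke flows}

Recall that a Brakke flow is unit-regular if it is smooth in a space-time neighborhood of each point of Gaussian density one. We denote a flow and its space-time support by the same letter, and its measures by $\mu_t$. In each situation below, the local monotonicity formula \cite{Ec} gives a uniform bound for the area ratios. We assume such a bound throughout and allow constants to depend on it. The following facts are standard.

\begin{itemize}
\item[(B1)] Every sequence of flows has a subsequence converging to a flow, and the supports converge. If the flows are defined for $t<0$, limit points of the supports at $t=0$ lie in the closure of the limit support \cite{Il,SW}.
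\item[(B2)] Where the limit is smooth, the convergence is smooth. This holds uniformly up to the final time if the limit extends smoothly to that time. If a flow is smooth in a ball of radius $R$ for $t_0-R^2\le t<t_0$, with scale-invariant bounds on its curvature and on the width of a tubular neighborhood, then it stays smooth in the half ball until time $t_0+cR^2$ (as far as it is defined), with scale-invariant bounds on all derivatives \cite{Br,Wh,SW}.
\item[(B3)] A flow supported in a connected smooth hypersurface is, for almost every $t$, an integer multiple of that hypersurface (the constancy theorem).
\item[(B4)] Call $(z_0,t_0)\in M$ a \emph{backward maximum} of a function $\varphi$ if $\varphi\le\varphi(z_0,t_0)$ at all nearby points of $M$ with $t\le t_0$. If $\varphi$ is smooth and $\nabla\varphi\ne0$ at such a point, then $\varphi_t\ge|\nabla\varphi|\dv(\nabla\varphi/|\nabla\varphi|)$ there \cite{AS,HW}.
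\item[(B5)] Tangent flows, at a point or at $-\infty$, are self-similar for $t<0$ \cite{Hu}. Their restrictions to $t<0$ form a connected set, being the limit set of a continuous precompact curve of space-time measures.
\end{itemize}

\subsection{The leaves and graphs over the cone}

We recall the description of the leaves; see \cite{HS} and \cite[Section~2]{ES}. We have $S^+=\{|y|=U(|x|)\}$, where $U(s)$ is smooth, even and positive, $0\le U'\le C$ and $U-sU'>0$ for $s\ge0$, and
\begin{equation}\label{ode}
\frac{U''}{1+U'^2}+\frac{pU'}s-\frac qU=0.
\end{equation}
Similarly $S^-=\{|x|=U_-(|y|)\}$, with $p$ and $q$ exchanged. Put $r:=\sqrt{1+\kappa^2}\,|x|$. The cones \eqref{range} are strictly minimizing, which means that $S^\pm$ can be normalized so that near infinity
\[
|y|=\kappa|x|\pm r^\gamma+O(r^{\gamma-\delta})\quad\text{on }S^\pm
\]
for some $\delta>0$. This expansion may be differentiated.

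Define $f:\R^{n+1}\to\R$ by
\[
f=\pm\lambda^m\ \text{ on }\lambda S^\pm,\qquad f=0\ \text{ on }\Co.
\]
Then $f$ is homogeneous of degree $m$, smooth off $\Co$, and increasing in $|y|$. On $S^\pm$ the normal component of $z$ is comparable to $|z|^\gamma$. Hence Euler's relation gives
\begin{equation}\label{f1}
|\nabla f|\asymp|z|^{m-1},\qquad |f|\asymp|z|^{m-1}\dist(z,\Co).
\end{equation}
Moreover,
\begin{equation}\label{f2}
f(z)=(1+o(1))\,r^{-\gamma}(|y|-\kappa|x|)\quad\text{as }|z|^{-m}f(z)\to0.
\end{equation}
Exchanging $x$ and $y$ replaces $f$ by a negative multiple of itself.

We call a flow a \emph{graph} in some region if it is smooth there and is given by $|y|=w(x,\omega,t)$, where $\omega=y/|y|\in S^q$. Then
\begin{equation}\label{pde}
w_t=\cN[w]:=\Bigl(\delta_{ab}-\frac{\xi_a\xi_b}{1+|\xi|^2}\Bigr)w_{ab}-\frac qw-\frac{|\nabla_\omega w|^2}{w^3(1+|\xi|^2)}.
\end{equation}
Here $\xi_a$ and $w_{ab}$ are the components of the gradient and Hessian of $w$ on $\R^{p+1}\times S^q$, with a factor $1/w$ for each spherical index. For $w=U(|x|)$, $\cN[w]$ is the left side of \eqref{ode}.

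We identify $(x,\omega)$ with the point $(x,\kappa|x|\omega)\in\Co$, whose norm is $r$. The \emph{height} $u:=w-\kappa|x|$ is then a function on a part of $(\Co\setminus\{0\})\times I$. For functions on the cone, $Q_R$ means its intersection with this set. The linearization of $\cN$ at $\kappa|x|$ is the Jacobi operator
\[
L=\Delta_{\Co}+(n-1)r^{-2}.
\]
Write $[u]:=|u|+r|\nabla u|+r^2|\nabla^2u|$. If $u,\tilde u$ are the heights of two flows and $[u]/r$, $[\tilde u]/r$ are small, then
\begin{equation}\label{quad}
|(\partial_t-L)(u-\tilde u)|\le Cr^{-3}([u]+[\tilde u])\,[u-\tilde u].
\end{equation}

We say that a flow in $Q_R$ has \emph{one sheet at scale $R$} if
\begin{equation}\label{sheet}
\frac12\le\frac{\mu_t(B_{R/2}\setminus B_{R/4})}{\mathcal H^n(\Co\cap B_{R/2}\setminus B_{R/4})}\le\frac32
\end{equation}
for all $t\in I$ with $|t|<R^2$.

\begin{lemma}\label{le-graph}
There is a constant $K$ with the following property. If a flow in $Q_1$ has one sheet at scale $1$ and $|f|\le\eps$ on it, with $\eps$ small, then it is a graph in $Q_{7/8}\cap\{|z|>K\eps^{1/m}\}$, and there
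\[
r^{j+2l}|\nabla^j\partial_t^lu|\le C_{jl}\,\eps r^\gamma\qquad(j,l\ge0).
\]
\end{lemma}

\begin{proof}
Suppose that, during a time interval $(t_0-s^2/100,t_0]$, we have $|f|\le\eta s^m$ on the flow in $B_s$, and \eqref{sheet} holds with $R=s$. If $\eta$ is small, then at time $t_0$ the flow is a graph in $B_{9s/10}\setminus B_{s/16}$, as close to $\Co$ as we wish in the scale-invariant $C^2$ norm. Indeed, after rescaling, a limit of such flows with $\eta\to0$ is supported in $\Co$ and has multiplicity one by (B3), so (B2) applies. In particular, \eqref{sheet} holds at time $t_0$ with $R=s/2$.

Apply this with $s=1,\frac12,\frac14,\dots$ as long as $\eps\le\eta s^m$. The total loss of time is at most $1/75$, so we obtain the graph on a slightly larger set than claimed. By \eqref{f1}, $|u|\le C\eps r^\gamma$. Since $u$ is the difference of two solutions of \eqref{pde}, interior estimates bound its derivatives.
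\end{proof}

\subsection{A maximum principle}

For $0<k\le1$ set
\[
f_k(x,y):=f(x,(1+k)y),\qquad \Phi_k:=\sgn(f_k)\,|f_k|^{2/m}.
\]
The function $\Phi_k$ is homogeneous of degree two and nondecreasing in $k$, and
\begin{equation}\label{fk}
0\le f_k-f\le Ck|z|^m.
\end{equation}

\begin{lemma}\label{le-max}
There is $c_0>0$ such that, for $0<k\le1$, the function $\Phi_k+c_0kt$ has no backward maximum on any flow. In particular, on the part of a flow in a compact cylinder, its maximum is attained on the parabolic boundary. The same holds for the maximum and the minimum of $f$.
\end{lemma}

\begin{proof}
For $\tau>0$, equation \eqref{ode} gives
\[
\cN[\tau U]=(1-\tau^2)\Bigl\{\frac{\tau U''U'^2}{(1+\tau^2U'^2)(1+U'^2)}-\frac q{\tau U}\Bigr\}.
\]
As $U''/(1+U'^2)\le q/U$, the expression in braces is at most $-q/(\tau U(1+\tau^2U'^2))$. The positive level sets of $f_k$ are dilations of $\{|y|=\tau U(|x|)\}$ with $\tau=1/(1+k)$. The negative ones are dilations of $\{|x|=\tau U_-(|y|)\}$ with $\tau=1+k$, and the same computation applies to $U_-$. For the zero set we use
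\begin{equation}\label{narrow}
\cN[\tau\kappa|x|]=p\kappa(\tau-\tau^{-1})/|x|<0\qquad(0<\tau<1).
\end{equation}
In all three cases the mean curvature vector points toward smaller values of $f_k$ and has length at least $ck/|z|$. Since $m>2$, \eqref{f1} gives $|\nabla\Phi_k|\ge c|z|$ where $f_k\ne0$. We can therefore fix $c_0$ so that
\[
|\nabla\Phi_k|\dv(\nabla\Phi_k/|\nabla\Phi_k|)>2c_0k\quad\text{where }f_k\ne0.
\]

We claim that, for any real $b\le2c_0k$, the function $\Phi_k+bt$ has no backward maximum $(z_0,t_0)$ with $z_0\ne0$. If $f_k(z_0)\ne0$, this is (B4). If $f_k(z_0)=0$, let $\varphi$ be the signed distance to the cone $\{f_k=0\}$, positive where $f_k>0$. At nearby earlier points of the flow we have $\varphi\le C(t_0-t)^{m/2}$. Thus $\varphi+\eta t$ has a backward maximum for every $\eta>0$, contrary to (B4) and \eqref{narrow}.

Now suppose that $\Phi_k+c_0kt$ has a backward maximum at $(0,t_0)$. Let $\sqrt{-t}\,\Sigma$ be a tangent flow there. By homogeneity, $\Phi_{k/2}\le\Phi_k\le c_0k$ on $\Sigma$. On the unit sphere, $f_{k/2}<0$ wherever $f_k\le0$. Hence $\Phi_{k/2}\to-\infty$ at infinity on $\Sigma$, and $\Phi_{k/2}$ has a maximum $b\le c_0k$ on $\Sigma$. The function $\Phi_{k/2}+bt$ is nonpositive on the tangent flow, and at $t=-1$ it vanishes at the maximum point. By the claim, used with $k/2$, this point is the origin, and so $b=0$.

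A tangent cone of $\Sigma$ at the origin is then a nonzero stationary integral cone contained in $\{|y|\le\tau\kappa|x|\}$ for some $\tau<1$. The least such $\tau$ is positive because $n>p+1$. For this $\tau$, the stationary cone touches $\{|y|=\tau\kappa|x|\}$ away from the origin. This again contradicts (B4) and \eqref{narrow}.

The assertion about the maximum of $f$ follows on letting $k\to0$. For the minimum, exchange $x$ and $y$.
\end{proof}

\subsection{The linearized equation}

Let $\nu$ be the unit normal of $\Co$ pointing toward $\{f>0\}$. The following solutions of $v_t=Lv$ are homogeneous under parabolic dilations:
\[
r^\gamma,\qquad \nu\cdot e,\qquad r^\gamma\Bigl(t+\frac{r^2}{2D}\Bigr),\qquad \nu\cdot Bz.
\]
Here $e\in\R^{n+1}$ and $B$ is a skew-symmetric matrix. Their degrees are $\gamma$, $0$, $\gamma+2$ and $1$. Note that $0\le\gamma+2<1$, with equality on the left only for $n=7$. Let $\cP$ be the span of these solutions. An element of $\cP$ of degree $d$ is bounded by $Cr^\gamma\vr^{d-\gamma}$.

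We fix two auxiliary exponents,
\[
\beta:=\gamma-\tfrac14,\qquad\beta':=\gamma-\tfrac12.
\]
Since $D\ge3$, we have $Lr^{\beta}=-cr^{\beta-2}$ and $Lr^{\beta'}=-c'r^{\beta'-2}$ with $c,c'>0$. Solving on exhausting domains with the barrier $r^{\beta'}$, we obtain the following fact.
\begin{itemize}
\item[(S)] Let $g$ be smooth with $|g|\le r^{\beta'-2}$. Assume that $g$ is defined on some $Q_R$, or is defined everywhere and vanishes for large negative $t$. Then $V_t-LV=g$ has a solution with $|V|\le Cr^{\beta'}$.
\end{itemize}

\begin{lemma}\label{le-local}
There is $\delta_0>0$ with the following property. Let $v_t=Lv$ and $|v|\le r^{\beta'}$ in $Q_1$. Then, in $Q_{1/2}$, the function $h=r^{-\gamma}v$ extends continuously to $r=0$ and satisfies
\[
|h|\le C,\qquad|h(z,t)-h(0,t')|\le C(r+|t-t'|).
\]
Moreover, there is $P\in\cP$, with coefficients bounded by $C$, such that
\[
|v-P|\le Cr^\gamma\vr^{m+\delta_0}\quad\text{in }Q_{1/2}.
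\]
\end{lemma}

\begin{proof}
The link of $\Co$ is a product of spheres, and its Laplace eigenvalues are
\[
(n-1)\Bigl(\frac{i(i+p-1)}p+\frac{l(l+q-1)}q\Bigr),\qquad i,l\ge0.
\]
Write the four smallest distinct ones as $n-1+\gamma_j(\gamma_j+n-2)$ with $\gamma_j\ge\gamma$. Then $\gamma_1=\gamma$, $\gamma_2=0$, $\gamma_3=1$ and $\gamma_4>1$. The first three eigenspaces consist of the constants, the functions $\nu\cdot e$, and the functions $\nu\cdot Bz$. Let $v_1,v_2,v_3$ be the projections of $v$ onto them, and let $v_4$ be the remainder.

Put $Y_j:=r^{-\gamma_j}\|v_j(r,\cdot,t)\|_{L^2}$, the norm being taken over the link. Where it is positive, $Y_j$ is a subsolution of
\begin{equation}\label{bessel}
Y_t=Y_{rr}+\frac{D_j-1}rY_r,\qquad D_j:=n+2\gamma_j.
\end{equation}
Also $Y_j\le Cr^{-a}$, where $a=\gamma_j-\beta'>0$. Since $a+\frac14<D_j-2$, the function $r^{-a-1/4}$ is a supersolution. The superposition of Gaussians
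\[
Z(r,t)=\int_0^\infty s^{(D_j-a)/2-1}(1+t+s)^{-D_j/2}e^{-r^2/(4(1+t+s))}\,ds
\]
is a positive solution. It equals $cr^{-a}$ at $t=-1$ and is bounded for $t\ge-3/4$. By comparison, $Y_j\le CZ+\eta r^{-a-1/4}$ for every $\eta>0$. Thus $Y_j\le C$ in $Q_{3/4}$, and interior estimates give $|v_4|\le Cr^{\gamma_4}$ in $Q_{1/2}$.

For $j\le3$, the coefficients of $r^{-\gamma_j}v_j$ are bounded solutions of \eqref{bessel}. With respect to $s^{D_j-1}ds$, the heat kernel of \eqref{bessel} is
\[
(2t)^{-1}(rs)^{-\mu}e^{-(r^2+s^2)/(4t)}I_\mu(rs/(2t)),\qquad\mu=D_j/2-1,
\]
which is smooth in $(r^2,t)$. A cutoff and Duhamel's formula show that the coefficients are smooth functions of $(r^2,t)$ in $Q_{1/2}$, with bounded derivatives. This gives the estimates for $h$. By Taylor's formula and \eqref{bessel},
\[
r^{-\gamma}v_1=b_0+b_1(t+r^2/(2D))+O(\vr^4),
\]
while the coefficients for $j=2,3$ are constant up to $O(\vr^2)$. The expansion follows with $\delta_0=\min(1,\gamma_4-1)$.
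\end{proof}

We say that an estimate holds \emph{in outer regions} if, for every $\eta>0$, it holds on $\{r\ge\eta\vr\}$ as $\vr\to\infty$, with constants depending on $\eta$.

\begin{lemma}\label{le-inf}
Let $\beta\le d<1$ and $0\le\alpha<1$. Suppose that a smooth function $W$ satisfies
\[
[W]\le Cr^\beta\vr^{d-\beta},\qquad|W_t-LW|\le Cr^{\beta-2}\vr^{d-\beta}\cdot\frac{\vr^\alpha}r
\]
wherever $\vr$ and $r/\vr^\alpha$ are large. Then for each $d'>d-(1-\alpha)/4$ there is $P\in\cP$ such that $W=P+O(\vr^{d'})$ in outer regions.
\end{lemma}

\begin{proof}
We may assume that $d'<d$ and $d'\notin\{\gamma,0,\gamma+2\}$. Note that $d'>\beta'$. Multiply $W$ by cutoff functions of $\vr$ and of $r/\vr^\alpha$ to obtain a globally defined function $\hat W$. Then $g:=\hat W_t-L\hat W$ vanishes for $\vr\le4$, and
\[
|g|\le Cr^{\beta-2}\vr^{d-\beta}(\vr^\alpha/r)^{1/4}\le Cr^{\beta'-2}\vr^{d'-\beta'}.
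\]
By a partition of unity write $g=\sum_{j\ge1}g_j$, with $g_j$ supported in $\{2^{j-1}\le\vr\le2^{j+1}\}$. By (S) there are $V_j$ with $(\partial_t-L)V_j=g_j$ and $|V_j|\le C2^{j(d'-\beta')}r^{\beta'}$.

Apply Lemma~\ref{le-local} to $V_j$ in $Q_{2^{j-2}}$. The part of degree $l$ of the resulting expansion has coefficients $O(2^{j(d'-l)})$. Let $P_j$ be the sum of the parts with $l<d'$. We use the expansion for $\vr<2^{j-3}$, and the separate bounds on $V_j$ and $P_j$ for $\vr\ge2^{j-3}$. This gives, for some $\delta>0$,
\[
|V_j-P_j|\le Cr^{\beta'}\vr^{d'-\beta'}\min(\vr/2^j,2^j/\vr)^\delta.
\]
Hence $V=\sum(V_j-P_j)$ solves $V_t-LV=g$ and satisfies $|V|\le Cr^{\beta'}\vr^{d'-\beta'}$.

The function $v=\hat W-V$ solves $v_t=Lv$, and $|v|\le Cr^{\beta'}(1+\vr)^{d-\beta'}$. By Lemma~\ref{le-local} in $Q_R$, it differs from an element of $\cP$ by at most $Cr^\gamma\vr^{m+\delta_0}R^{d-1-\delta_0}$ in $Q_{R/2}$. Letting $R\to\infty$, we get $v\in\cP$.
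\end{proof}

\section{Proof of Theorem~\ref{thm-L}}\label{sec-L}

Here is the plan. We first show that, on a flow close to $\Co$, the function $f$ is approximated by $r^{-\gamma}v$, where $v$ solves the linearized equation. The approximation is uniform up to the vertex, where the flow need not be a graph or even smooth. From this we deduce that an ancient flow asymptotic to $\Co$ approaches it at a power rate, and then that its height has a leading term in $\cP$ of degree less than one. A term $\nu\cdot e$ is removed by a translation. If the leading term is a multiple of $r^\gamma$, then $f$ has a limit at infinity and is constant by the maximum principle. In the remaining case the flow crosses the cone, and if it is eternal it must change its topology.

\subsection{Linearization at the cone and control of the vertex}

\begin{proposition}\label{pr-lin}
Let $M^i$ be flows in $Q_1$ with one sheet at scale $1$. Assume $|f|\le\eps_i$ on $M^i$, where $0<\eps_i\to0$. Then, along a subsequence, $u_i/\eps_i$ converges smoothly on each set $Q_{1/2}\cap\{r>\eta\}$ to a solution of $v_t=Lv$ with $|v|\le Cr^\gamma$. For $h=r^{-\gamma}v$ we have
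\begin{equation}\label{lin}
f(z_i)/\eps_i\to h(z,t)\quad\text{whenever}\quad M^i\cap Q_{1/4}\ni(z_i,t_i)\to(z,t).
\end{equation}
In particular, $\eps_i^{-1}\sup_{M^i\cap Q_s}|f|\to\sup_{Q_s}|h|$ for $0<s\le1/4$.
\end{proposition}

\begin{proof}
The convergence to $v$ follows from Lemma~\ref{le-graph} and \eqref{quad}. Put $\lambda_i=\eps_i^{1/m}$, and let $\hat u_i$ be $u_i$ cut off between $r=2K\lambda_i$ and $r=4K\lambda_i$. By \eqref{quad},
\[
|(\partial_t-L)\hat u_i|\le C\eps_ir^{\gamma-2}(\lambda_i/r)^{1/2}\quad\text{in }Q_{3/4}.
\]
By (S), there are solutions $v_i$ of $v_t=Lv$ in $Q_{3/4}$ with
\[
|\hat u_i/\eps_i-v_i|\le Cr^\gamma(\lambda_i/r)^{1/2}.
\]
They satisfy $|v_i|\le Cr^{\beta'}$, so Lemma~\ref{le-local} shows that $r^{-\gamma}v_i\to h$ uniformly in $Q_{3/8}$. Together with \eqref{f2}, this proves \eqref{lin} for sequences in $Q_{1/3}$ with $|z_i|/\lambda_i\to\infty$.

It remains to treat sequences with $|z_i|=O(\lambda_i)$. Set $h_0=h(0,t)$ and choose $N$ with $2-c_0N<-|h_0|^{2/m}$. Put
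\[
k_i=N\lambda_i,\qquad s_i=\lambda_i^{1-1/(2m)}.
\]
Then $s_i\to0$, $s_i/\lambda_i\to\infty$ and $k_is_i^m=o(\eps_i)$. By \eqref{fk}, $f_{k_i}=f+o(\eps_i)$ on $\bar B_{s_i}$. Consider the function $\Phi_{k_i}(z')+c_0k_i(t'-t_i)$ at the points $(z',t')$ of $M^i$ in $\bar B_{s_i}\times[t_i-\lambda_i,t_i]$. On the bottom it is at most $(2-c_0N)\lambda_i^2$. On the lateral boundary it is at most $(\sgn(h_0)|h_0|^{2/m}+o(1))\lambda_i^2$, by the case already proved. By Lemma~\ref{le-max}, the latter bound holds at $(z_i,t_i)$. Hence $\limsup f(z_i)/\eps_i\le h_0$. The opposite inequality follows by exchanging $x$ and $y$.
\end{proof}

For a flow $M$ in $Q_R$, define
\[
E(R):=\min_{O\in O(n+1)}\ R^{-m}\sup_{(z,t)\in M\cap Q_R}|f(Oz)|.
\]
We call the scale $R$ \emph{good} if $M$ has one sheet at scale $R$ and $E(R)\le\eps_0$. If the constant $\eps_0$ is small, then (B1), (B2) and Lemma~\ref{le-graph} give the following.
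\begin{itemize}
\item[(G1)] If $M^i$ converges in $Q_R$ to a rotation of $\Co$, then all scales in a given compact subset of $(0,R)$ are good for large $i$.
\item[(G2)] If $R$ and $2R$ are good for each $M^i$, then $R$ is good for the limit.
\item[(G3)] If $R$ is good, then in $Q_{3R/4}\cap\{|z|>R/16\}$ the flow is a graph over a rotation of $\Co$, and its second fundamental form satisfies $|A|\asymp1/R$.
\end{itemize}

\begin{proposition}\label{pr-three}
One can fix $\theta\in(0,1/4)$ and $\eps_0>0$ so that, for every good scale $R$,
\[
E(\theta R)\le\tfrac12\max\{E(R),E(\theta^2R)\}.
\]
\end{proposition}

\begin{proof}
We may assume $R=1$. Consider flows $M^i$ with one sheet at scale $1$ and $0<\eps_i:=E_i(1)\to0$, rotated so that $|f|\le\eps_i$. Let $v$ be given by Proposition~\ref{pr-lin}. We claim that, for $0<s\le1/4$,
\[
\frac{E_i(s)}{\eps_i}\to e(s):=\min_B\ s^{-m}\sup_{Q_s}r^{-\gamma}|v-\nu\cdot Bz|.
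\]
Indeed, if $B_i\to B$, then rotating $M^i$ by $\exp(\eps_iB_i)$ preserves the bound $|f|\le C\eps_i$ and adds $\sqrt{1+\kappa^2}\,\nu\cdot Bz$ to $v$. So the claim follows from Proposition~\ref{pr-lin} if the optimal $O_i$ at scale $s$ can be taken in this form, along a subsequence. In a fixed annulus in $B_s$, the graph $M^i$ is within $C_s\eps_i$ of both $\Co$ and $O_i^{-1}\Co$. Hence $O_i$ is within $C_s\eps_i$ of the symmetry group of $\Co$. This group preserves $|f|$, and the claim is proved.

Let $P$ be the expansion of $v$ from Lemma~\ref{le-local}, with homogeneous parts $P_d$. Fix a norm on $\cP$ and put $\pi(s)=\sum_{d<1}s^{d-1}\|P_d\|$. By scaling and equivalence of norms on $\cP$,
\[
e(s)\le C(\pi(s)+s^{\delta_0}),\qquad\pi(s)\le C(e(s)+s^{\delta_0}).
\]
Every degree $d<1$ satisfies $1-d\ge m-2$, so $\pi(\theta)\le\theta^{m-2}\pi(\theta^2)$. Therefore
\[
e(\theta)\le C\theta^{m-2}(e(\theta^2)+1)+C\theta^{\delta_0}\le\tfrac14\max\{1,e(\theta^2)\}
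\]
for a small $\theta$ independent of the sequence. For this $\theta$, no sequence of counterexamples with $\eps_i\to0$ can exist.
\end{proof}

\begin{corollary}\label{co-good}
\begin{itemize}
\item[(i)] A flow for which all scales are good is a rotation of $\Co$.
\item[(ii)] If one tangent flow of a flow, at a given point or at $-\infty$, equals $\Co$ for $t<0$, then each tangent flow there equals a rotation of $\Co$ for $t<0$.
\item[(iii)] If all large scales are good for an ancient flow $M$, then after a rotation $|f|\le C(1+\vr)^{m-\delta}$ on $M$ for some $\delta>0$.
\item[(iv)] If $M$ is asymptotic to $\Co$, then all large scales are good, and {\rm(iii)} holds without rotation.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Proposition~\ref{pr-three} gives $\sup E\le\frac12\sup E$, so $E\equiv0$. Now use Lemma~\ref{le-graph}.

(ii) Take $I=(-\infty,0)$. For a self-similar flow near a rotation of $\Co$, the scale $1$ is good by (G1), and hence so is every scale. By (i), the rotations of $\Co$ form an open subset of the set of tangent flows. This subset is also closed, and (B5) applies.

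(iii) The numbers $\sup_{j\ge J}E(\theta^{-j})$ decrease by a factor $1/2$ at each step for large $J$. Thus $E(\theta^{-j})\le C2^{-j}$. The optimal cones at consecutive scales differ by a rotation of size $O(2^{-j})$, so they converge at this rate. The bound follows from \eqref{f1}.

(iv) By (G1), it suffices to show that each blowdown is a rotation of $\Co$ for all $t\in I$. By (ii), we only have to check that a flow equal to $\Co$ for $t<0$ remains equal to $\Co$. By (B2), near $|z|=R$ it is a graph for $|t|\le cR^2$, with scale-invariant bounds. Its height vanishes for $t\le0$, so $|u|\le CR(t/R^2)^2$ and $|f|\le Ct^2R^{m-4}$ there. Letting $R\to\infty$ in Lemma~\ref{le-max} gives $f=0$ on the flow. The multiplicity is one by (B3).
\end{proof}

\subsection{The leading term of an ancient flow}

\begin{proposition}\label{pr-lead}
Let $M\ne\Co$ be asymptotic to $\Co$. Then there is a nonzero $P\in\cP$, homogeneous of some degree $d<1$, such that
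\[
u=P+o(\vr^d)\quad\text{in outer regions}.
\]
This relation may be differentiated. If $P=br^\gamma$, then $M$ is the static leaf $\{f=b\}$. If $P=ar^\gamma(t+r^2/(2D))$, then
\begin{equation}\label{mode}
f=a\Bigl(t+\frac{|z|^2}{2D}\Bigr)+o(\vr^2)\quad\text{on $M$ as }\vr\to\infty.
\end{equation}
\end{proposition}

\begin{proof}
Let $G(R)=\sup_{M\cap Q_R}|f|$. We first show that, for any $d<1$,
\begin{equation}\label{in-out}
u=O(\vr^d)\text{ in outer regions}\quad\Longrightarrow\quad G(R)=O(R^{d-\gamma}).
\end{equation}
Under this hypothesis there is $C$ such that
\[
G(R)\le8^{-4}G(8R)+CR^{d-\gamma}\quad\text{for large }R.
\]
Otherwise there are $R_i\to\infty$ with $G(R_i)>8^{-4}G(8R_i)+iR_i^{d-\gamma}$. Apply Proposition~\ref{pr-lin} at the scales $8R_i$, with $\eps_i=(8R_i)^{-m}G(8R_i)$. Since $R_i^{d-\gamma}/G(8R_i)\to0$, the limit $v$ is zero. Hence $G(R_i)/G(8R_i)\to0$, a contradiction. Iterating the inequality and using $G(R)=O(R^3)$, we get \eqref{in-out}.

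Let $d_*$ be the infimum of all $d$ with $G(R)=O(R^{d-\gamma})$. By Corollary~\ref{co-good}, $d_*<1$. Since $G$ is nondecreasing and not identically zero, $d_*\ge\gamma$. Take $d_1\in(d_*,1)$ and $\alpha=(d_1-\gamma)/m<1$. By Lemma~\ref{le-graph} and \eqref{quad},
\[
[u]\le Cr^\gamma\vr^{d_1-\gamma},\qquad|u_t-Lu|\le Cr^{-2}(\vr^\alpha/r)^m[u]
\]
wherever $\vr$ and $r/\vr^\alpha$ are large. Thus Lemma~\ref{le-inf} applies. If $d_1$ is close to $d_*$, it gives $u=\tilde P+O(\vr^{d'})$ in outer regions, with $\tilde P\in\cP$ and $d'<d_*$. By \eqref{in-out} and the definition of $d_*$, $\tilde P$ has a nonzero part of degree at least $d_*$. Let $P$ be its part of highest degree $d$. Then $d\le d_1<1$, $u=P+o(\vr^d)$ in outer regions, and $G(R)=O(R^{d-\gamma})$ by \eqref{in-out}.

We may now apply Proposition~\ref{pr-lin} at arbitrary scales $R_i\to\infty$, with $\eps_i=CR_i^{d-1}$. The limit is always $P/C$. This justifies differentiation, and \eqref{lin} gives \eqref{mode}. If $P=br^\gamma$, then \eqref{lin} shows that $f\to b$ on $M$ as $\vr\to\infty$. By Lemma~\ref{le-max}, $f\equiv b$ on $M$. The multiplicity is one by (B3), since $M$ is a graph far out.
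\end{proof}

We call $P$ the \emph{leading term} of $M$. In outer regions $|\nabla u|\to0$. Hence translating $M$ by a vector $e$ changes its height there by
\begin{equation}\label{transl}
\sqrt{1+\kappa^2}\,\nu\cdot e+o(1).
\end{equation}

\begin{corollary}\label{co-alt}
Let $M$ be asymptotic to $\Co$. After a translation in space, $M$ is the static cone, or a static leaf, or satisfies \eqref{mode} with $a\ne0$.
\end{corollary}

\begin{proof}
Proposition~\ref{pr-lead} applies directly unless the leading term has degree zero and contains a term $\nu\cdot e$. In that case remove this term by \eqref{transl}. If something remains, which is possible only for $n=7$, the new leading term is $ar^\gamma(t+r^2/(2D))$ with $a\ne0$. Otherwise the new height is $o(1)$ in outer regions. The translated flow is then $\Co$ or has leading term $br^\gamma$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm-L}}

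\begin{lemma}\label{le-link}
Let $M$ be an eternal flow, asymptotic to $\Co$, which satisfies \eqref{mode} with $a\ne0$. Then $M$ is not a limit of smooth properly embedded flows defined in domains exhausting $\R^{n+1}\times\R$.
\end{lemma}

\begin{proof}
By symmetry assume $a<0$. For large $R$, consider the discs
\[
X=\bar B_R\cap\{y=0\},\qquad Y=\bar B_R\cap\{x=0\}.
\]
We have $f\le0$ on $X$ and $f\ge0$ on $Y$. By \eqref{mode}, $f>0$ on $M_{-R^2}\cap\bar B_R$ and $f<0$ on $M_{R^2}\cap\bar B_R$. So the flow misses $X$ at time $-R^2$ and misses $Y$ at time $R^2$. For $|t|\le R^2$, near $\partial B_R$ it is a graph which is $C^1$-close to $\Co$. In particular it is transversal to $\partial B_R$, it misses $\partial X$ and $\partial Y$, and it meets a quarter circle from $\partial X$ to $\partial Y$ exactly once, transversally.

By (B1) and (B2), a smooth flow $M'$ sufficiently close to $M$ has the same properties. By isotopy extension, there is an isotopy $\phi_t$ of $\bar B_R$, starting from the identity and fixing $\partial X\cup\partial Y$, which carries $M'_{-R^2}\cap\bar B_R$ to $M'_t\cap\bar B_R$. The discs $\phi_{R^2}(X)$ and $Y$ both miss $M'_{R^2}$. They lie in different components of $\bar B_R\setminus M'_{R^2}$, because their boundaries are joined by an arc crossing $M'_{R^2}$ once. Hence they are disjoint.

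On the other hand, $X$ and $Y$ meet transversally in one point, and during the isotopy neither disc meets the boundary of the other. Their intersection number modulo two therefore remains one, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-L}]
(i) Apply Corollary~\ref{co-alt} with $I=\R$. The first alternative is excluded by smoothness, and the third by Lemma~\ref{le-link}.

(ii) If $M\ne\Co$, its leading term $P$ does not change sign. Suppose $P=\nu\cdot e+ar^\gamma(t+r^2/(2D))$. The function $\nu\cdot e$ has mean zero on the link, and $t+r^2/(2D)$ changes sign for $t<0$. Averaging gives $a=0$ and then $e=0$, which is impossible. So $P=br^\gamma$, and Proposition~\ref{pr-lead} applies.
\end{proof}

\section{Proofs of Theorems~\ref{thm-E} and~\ref{thm-C}}\label{sec-C}

In this section $I=(-\infty,0)$. A dilation by the factor $R$ multiplies the constant $a$ in \eqref{mode} by $R^{m-2}$, and exchanging $x$ and $y$ reverses its sign. It is therefore enough to study flows asymptotic to $\Co$ with
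\begin{equation}\label{norm}
f=-t-\frac{|z|^2}{2D}+o(\vr^2)\quad\text{on $M$ as }\vr\to\infty.
\end{equation}
By \eqref{f1}, this condition is preserved by translations in time, and also by translations in space if $n\ge8$, since then $m<3$. Put
\[
\lambda=\lambda(t):=|t|^{1/m},\qquad\sigma:=|x|+\lambda,\qquad U_\lambda(x):=\lambda U(|x|/\lambda).
\]

\begin{lemma}\label{le-tip}
Let $M$ be asymptotic to $\Co$ and satisfy \eqref{norm}. Outside a bounded subset of space-time, $M$ is a graph, and
\[
\sigma^{j-1}|\nabla_x^j\nabla_\omega^l(w-U_\lambda)|\to0\quad\text{as }\vr\to\infty\qquad(j,l\ge0).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{le-graph}, $M$ is a graph where $\vr$ and $r/\vr^{2/m}$ are large. There the scale-invariant norms of $u$ are bounded by $C\vr^2r^{-m}\le C(r^{2-m}+(\lambda/r)^m)$. This proves the assertion along sequences with $|z|/\lambda\to\infty$.

For the rest, let $t_i\to-\infty$ and rescale $M$ about $(0,t_i)$ by the factor $1/\lambda(t_i)$. As $\lambda(t_i)^2=o(|t_i|)$, any limit is eternal, and by \eqref{norm} it is supported in $S^+$. It is a graph far out, so it has multiplicity one by (B3). The convergence is smooth by (B2).
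\end{proof}

\begin{proposition}\label{pr-uniq}
Let $M$ and $\tilde M$ be asymptotic to $\Co$ and satisfy \eqref{norm}. After a translation in space and time, they coincide for all sufficiently negative $t$.
\end{proposition}

\begin{proof}
For large $\vr$, the difference $W=w-\tilde w$ solves the linear parabolic equation $W_t=\cL W$, where $\cL=\int_0^1\cN'[\tilde w+sW]\,ds$. By Lemma~\ref{le-tip}, the coefficients of $\cL$ approach those of $\cN'[U_\lambda]$ at the scale $\sigma$ as $\vr\to\infty$.

\emph{Step 1: a supersolution.} We invert the linearized operator on the leaf by quadrature, as in \cite{St1}. The function $\psi=U-sU'$ is positive and solves $\cN'[U]\psi=0$. For $g=g(s)$ we have
\[
\cN'[U](\psi g)=\frac{\psi}{1+U'^2}\,\frac{(Jg')'}J,\qquad
J(s):=\frac{s^p\psi^2}{1+U'^2}\exp\Bigl(p\int_0^s\frac{U'(s_1)^2}{s_1}\,ds_1\Bigr).
\]
At infinity $\psi\sim cs^\gamma$. Since $p\kappa^2=q$, we also have $J\sim cs^{D-1}$ and $J'/J\sim(D-1)/s$. Take
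\[
g(s)=\int_s^\infty\frac1{J(s_1)}\int_0^{s_1}J(s_2)(1+s_2^2)^{-9/8}\,ds_2\,ds_1.
\]
As $D>9/4$, we have $g\sim cs^{-1/4}$. Thus $F=\psi g$ is a smooth positive function of $x$, $F\sim cs^\beta$ together with two derivatives, and
\[
\cN'[U]F\le-c(1+s)^{\beta-2}.
\]
Since $Lr^\beta=-cr^{\beta-2}$, we can interpolate at large $s$ so that this inequality persists and $F$ is exactly a multiple of $s^\beta$ near infinity.

Set $F_\lambda=\lambda^\beta F(|x|/\lambda)\asymp\sigma^\beta$. Its time derivative vanishes unless $|x|\le C\lambda$, and there it is $O(F_\lambda/|t|)=o(\sigma^{-2}F_\lambda)$. Hence
\begin{equation}\label{super}
(\partial_t-\cL)F_\lambda\ge c\sigma^{-2}F_\lambda\quad\text{for large }\vr.
\end{equation}

\emph{Step 2: if $W=O(\vr^d)$ in outer regions, then}
\begin{equation}\label{W}
|W|\le C\sigma^\beta\vr^{d-\beta}\quad\text{for all large }\vr.
\end{equation}
Consider the region $\{|x|\le\eta|t|^{1/2},\ t\le t_0\}$. If $\eta$ is small and $-t_0$ is large, then $\sigma^2/|t|$ is small there. By \eqref{super},
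\[
F_\lambda\cdot\bigl(C_1|t|^{(d-\beta)/2}+\eps t^2\bigr)
\]
is then a positive supersolution for all $C_1,\eps>0$. For a suitable $C_1$ it dominates $|W|$ on the lateral boundary. It also dominates $|W|$ as $t\to-\infty$, because $|W|\le C|t|^{1/2}$ and $\beta>-3$. Comparison and the limit $\eps\to0$ give \eqref{W} in this region. The remaining points with large $\vr$ lie in an outer region.

\emph{Step 3: either $W=0$ for all sufficiently negative $t$, or $W=P+o(\vr^d)$ in outer regions for some nonzero $P\in\cP$, homogeneous of degree $d$.} By \eqref{norm} and \eqref{f2}, $W=o(\vr^{\gamma+2})$ in outer regions. Let $d_*\le\gamma+2$ be the infimum of all $d$ such that $W=O(\vr^d)$ in outer regions.

If $d_*<\beta$, then $W/F_\lambda\to0$ as $\vr\to\infty$, by \eqref{W}. By \eqref{super}, this quotient has no positive maximum and no negative minimum in $\{t\le t_0\}$. So it vanishes there.

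If $d_*\ge\beta$, take $d_1\in(d_*,1)$. By \eqref{W} and interior estimates, $[W]\le Cr^\beta\vr^{d_1-\beta}$ where $\vr$ and $r/\vr^{2/m}$ are large. By \eqref{quad}, Lemma~\ref{le-inf} applies with $\alpha=2/m$. For $d_1$ close to $d_*$, it gives $W=\tilde P+O(\vr^{d'})$ with $d'<d_*$. By the definition of $d_*$, $\tilde P$ has a nonzero part of degree at least $d_*$. We take for $P$ its part of highest degree.

\emph{Step 4: choice of the translation.} Suppose the second alternative of Step~3 holds. Since $W=o(\vr^{\gamma+2})$, either $P=br^\gamma$, or $n\ge8$ and $P=\nu\cdot e$. In the latter case translate $\tilde M$ in space. This preserves \eqref{norm}, and by \eqref{transl} we can achieve $W=o(1)$ in outer regions. After applying Step~3 again, we are left with the case $W=br^\gamma+o(\vr^\gamma)$.

Exchanging the flows if necessary, assume $b>0$. By Proposition~\ref{pr-lead}, $\tilde u_t=-r^\gamma+o(\vr^\gamma)$ in outer regions. Replacing $\tilde M_t$ by $\tilde M_{t-b}$ therefore gives $W=o(\vr^\gamma)$. No nonzero element of $\cP$ has degree less than $\gamma$, so the first alternative of Step~3 now holds.
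\end{proof}

We will also use forward uniqueness in the following form.
\begin{itemize}
\item[(F)] Let $w$ solve \eqref{pde} on $\R^{p+1}\times S^q\times(-\infty,T)$. Assume that $1/w$ and all derivatives of $w$ are bounded on compact time intervals. Then a flow that agrees with the graph of $w$ up to some time agrees with it as long as both are defined.
\end{itemize}
Indeed, by (B2) the flow remains a graph with bounded derivatives for a definite time beyond any time of agreement. The maximum principle then applies to the bounded difference of the two solutions.

\begin{proof}[Proof of Theorem~\ref{thm-E}]
We push a leaf across the cone by moving its boundary, and we blow up at the resulting singularity.

\emph{Step 1: approximating flows.} For small $\eps>0$, let $g(t)$ be a smooth function, constant for $t\le0$ and for $t\ge1$, with $-C\eps\le g'<0$ on $(0,1)$. Choose it so that the value of $f$ at $|x|=1$, $|y|=g(t)$ goes from $\eps$ to $-\eps$. Let $w(s,t)$, $s=|x|\le1$, be the maximal solution of \eqref{pde} with $w(1,t)=g(t)$ and $w=U_{\eps^{1/m}}$ for $t\le0$. Let $T_\eps>0$ be its existence time. By the maximum principle, $w_t<0$ for $t>0$, $s<1$. By Lemma~\ref{le-max}, $|f|\le\eps$ on the graph.

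The function $g(t)$ is a supersolution, so $w_s(1,t)\ge0$. By Lemma~\ref{le-max}, at each time the graph lies above the level set of $f$ through its boundary, so $w_s(1,t)\le C$. The function $\zeta=w_s$ solves
\begin{equation}\label{slope}
\zeta_t=\Bigl(\frac{\zeta_s}{1+\zeta^2}\Bigr)_s+\frac ps\zeta_s+\Bigl(\frac q{w^2}-\frac p{s^2}\Bigr)\zeta,\qquad\zeta(0,t)=0.
\end{equation}
Hence $\zeta\ge0$, and $\zeta$ is bounded on bounded time intervals on which $w(0,t)$ is bounded below. Thus $w(0,t)\to0$ as $t\to T_\eps$ if $T_\eps<\infty$.

Suppose $T_\eps=\infty$. Choose $k$ so small that $\Phi_k<0$ on the boundary for $t\ge1$. Since $\Phi_k>0$ at the points of the graph with $x=0$, Lemma~\ref{le-max} is violated on a long time interval $[1,t_1]$. So $T_\eps<\infty$. Let $M^\eps$ be the flow in $B_1\times(-\infty,0)$ obtained by shifting $T_\eps$ to $0$. Its closure contains $(0,0)$.

As $\eps\to0$, the profile curves converge to the segment $w=\kappa s$. They are monotone, so their length element is at most $ds+dw$. Hence the areas are bounded, and the multiplicity of any limit lies in $[1,\sqrt2]$. By (B3), $M^\eps\to\Co$.

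\emph{Step 2: the blowup scale.} Let $R_\eps$ be the infimum of all $R$ such that every scale in $[R,1/2]$ is good for $M^\eps$. By (G1), $R_\eps\to0$. We claim that $R_\eps>0$.

By Lemma~\ref{le-graph}, $M^\eps$ extends smoothly to $t=0$ near $|z|=1/4$. By the strong maximum principle, its mean curvature $H$ is bounded away from zero on the parabolic boundary of $B_{1/4}\times[-T_\eps/2,0)$. The quotient $|A|^2/H^2$ obeys the maximum principle \cite{Hu}, so it is bounded in this cylinder. If $R_\eps=0$, then by (G2) and Corollary~\ref{co-good}(i) a tangent flow at $(0,0)$ is a rotation of $\Co$. The convergence is smooth away from the vertex, and on $\Co$ we have $H=0$ and $A\ne0$. This contradiction proves the claim.

\emph{Step 3: the limit.} Let $M$ be a limit of the flows $M^\eps$ rescaled by $1/R_\eps$. It is ancient and $O(p+1)\times O(q+1)$-invariant, and its closure contains $(0,0)$. By (G2), all scales $R>1$ are good. By Corollary~\ref{co-good}(iii), $M$ is asymptotic to a rotation of $\Co$, which must be $\Co$ by invariance. By (G1) and the definition of $R_\eps$, $M\ne\Co$.

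The leading term of $M$ is invariant. It is not $br^\gamma$, because leaves stay away from the origin. So it is $ar^\gamma(t+r^2/(2D))$, and $a<0$ because $u_t\le0$. After a dilation, \eqref{norm} holds.

By Lemma~\ref{le-tip}, for large negative $t$ the flow is an entire graph $|y|=w(|x|,t)$ with bounded derivatives. Continue $w$ to a maximal solution of the Cauchy problem, defined for $t<T$. By (F), it describes $M$ for $t<\min(T,0)$. As $M$ reaches the origin at time $0$, we have $T\le0$. The inequalities $w_s\ge0$ and $w_t\le0$ pass to the limit, and $w_t<0$ by the strong maximum principle. By \eqref{slope} and maximality, $w(0,t)\to0$ as $t\to T$. We obtain $\cA^+$ by shifting $T$ to $0$. It satisfies \eqref{norm}, and its asymptotic properties follow from \eqref{norm} and Lemma~\ref{le-tip}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-C}]
By Corollary~\ref{co-alt}, we may assume that \eqref{mode} holds with $a\ne0$. If $a<0$, a dilation gives \eqref{norm}. By Proposition~\ref{pr-uniq}, a translate of $M$ coincides with $\cA^+$ for large negative $t$. By (F), the two flows coincide as long as both are defined. If $a>0$, we exchange $x$ and $y$ and obtain $\cA^-$.
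\end{proof}

\section{An application to singularities}\label{sec-appl}

Consider a smooth flow which develops a singularity with tangent flow $\Co$. Fang and Han \cite{FH} have recently proved that this tangent flow is unique. We describe the flow at the much smaller scale of its curvature. Stolarski \cite[Theorem~1.3]{St2} showed that, if the mean curvature is bounded, some sequence of rescalings converges to a leaf. The next theorem needs no curvature assumption and applies to every sequence of times.

\begin{theorem}\label{thm-B}
Let $M_t$, $-1<t<0$, be a smooth properly embedded mean curvature flow in a neighborhood of $0\in\R^{n+1}$, and let $\Co$ be a tangent flow at $(0,0)$. For $t$ near $0$, let $z(t)$ be a point at which $|A|$ attains its maximum over $M_t\cap\bar B_{\sqrt{-t}}$, and let $1/\ell(t)$ be this maximum. Then
\[
|z(t)|+\ell(t)=o(\sqrt{-t})\quad\text{as }t\to0.
\]
Every sequence $t_i\to0$ has a subsequence along which the flows
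\[
\ell(t_i)^{-1}\bigl(M_{t_i+\ell(t_i)^2t}-z(t_i)\bigr)
\]
converge, smoothly on compact subsets of $\R^{n+1}\times\R$, to a static hypersurface congruent to a leaf.
\end{theorem}

\begin{proof}
Let $M^i$ be the flow rescaled about $(0,t_i)$ by the factor $2/\sqrt{-t_i}$. By Corollary~\ref{co-good}(ii), a subsequence converges to a rotation of $\Co$ for $t<4$. We use the two-sided cylinders $Q_R$, corresponding to $I=\R$.

Call $(z,R)\in\bar B_1\times(0,1]$ \emph{admissible} if all scales in $[R,1]$ are good for $M^i-z$. Let $R_i^*$ be the infimum of $R$ over the admissible pairs. By (G1), $R_i^*\to0$. By (G3) and the smoothness of $M^i$, $R_i^*>0$. Choose admissible pairs $(z_i,R_i)$ with $R_i\le2R_i^*$. The curvature of $M^i_0$ stays bounded away from the origin, so (G3) implies $z_i\to0$.

Let $M^\infty$ be a limit of the flows $M^i-z_i$ rescaled by $1/R_i$. It is eternal, and by (G2) and Corollary~\ref{co-good}(iii) it is asymptotic to a rotation of $\Co$. By Corollary~\ref{co-alt} and Lemma~\ref{le-link}, it is static and congruent either to a leaf or to $\Co$.

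Suppose that $M^\infty$ is a cone with vertex $z'$, and put $z_i'=z_i+R_iz'$. Since $R_i/4<R_i^*$, some scale $s_i\in[R_i/4,1]$ is not good for $M^i-z_i'$. Rescale this flow by $1/s_i$ and pass to a subsequential limit. If $s_i/R_i$ is bounded, the limit is a rotation of $\Co$ by our supposition. If $s_i$ is bounded below, the same is true by the convergence of $M^i$. In the remaining case $s_i\to0$ and $(z_i'-z_i)/s_i\to0$. Then all scales are good for the limit by (G2), and it is a rotation of $\Co$ by Corollary~\ref{co-good}(i). In each case (G1) shows that $s_i$ is good for large $i$, a contradiction.

Thus $M^\infty$ is congruent to a leaf, and the convergence is smooth by (B2). Together with (G3), this gives
\[
|A|\le\frac C{R_i+|z-z_i|}\ \text{ on }M^i_0\cap\bar B_2,\qquad\max_{M^i_0\cap\bar B_2}|A|\ge\frac c{R_i}.
\]
So the maximum is comparable to $1/R_i$ and is attained within distance $CR_i$ of $z_i$. The rescalings in the theorem therefore differ from those defining $M^\infty$ by translations and dilations ranging in a compact set. This proves the convergence. The first assertion follows from $z_i\to0$ and $R_i\to0$, since the sequence $t_i$ was arbitrary.
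\end{proof}

\end{document}
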